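\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\eps}{\epsilon}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\AK}{{\mathcal A}_K}
\newcommand{\Kh}{\widehat K}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\cQ}{\mathcal Q}

\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{question}[subsection]{Question}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
\numberwithin{equation}{section}

\begin{document}
\title[Infinite sum-product patterns]{A double ergodic theorem for the affine group of a field and infinite sum-product patterns}
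\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for every finite coloring of an infinite field and every $k$ there are infinite sets $B_1,\dots,B_k$ which lie in one color class together with all the sumsets $B_a+B_b$ and product sets $B_aB_b$, $a\neq b$. This extends the $\{x,x+y,xy\}$ theorem of Bergelson and Moreira from single elements to infinite sets. The proof rests on a structure theorem for the correlations $\int\phi(y)f(y+u)g(uy)\,d\mu(y)$ of an action of the affine group. We also show that every set of positive density along a double F\o lner sequence has a dilate containing $(B_1+B_2)\cup B_1B_2$ with $B_1,B_2$ infinite, and we answer in the negative a question of Bergelson and Moreira on triple intersections.
\end{abstract}
\maketitle

\section{Introduction}
It follows from Ramsey's theorem that every finite coloring of $\N$ admits a monochromatic sumset $B_1+B_2$ of two infinite sets, and likewise a monochromatic product set $B_1B_2$. It is much harder to put sums and products in the same color, even for single elements. Bergelson and Moreira \cite[Theorem 1.2]{BM} showed that every finite coloring of a countable\footnote{Countable fields are always assumed to be infinite.} field has a monochromatic triple $\{x,x+y,xy\}$, and Moreira \cite{Moreira} later proved this in $\N$ (see \cite{RT} for a density version). The pattern $\{x,y,x+y,xy\}$ was found in large fields of prime order by Green and Sanders \cite{GS} and in $\Q$ by Bowen and Sabok \cite{BS}. Hindman's conjecture, which asks for $k$ elements with all their subset sums and products in one color, was proved in $\Q$ by Alweiss \cite{Alweiss} and in $\N$ in the recent preprint \cite{OpenAI}.

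All these patterns are finite, and infinite ones behave differently. There is a finite coloring of $\N$ for which no infinite set has monochromatic pairwise sums and products \cite{Hindman,HIL}, and partial results in the same direction hold in $\Q$ \cite{HIL}. On the positive side, Griffin \cite{Griffin} finds infinite sequences in $\N$ with monochromatic sums and monochromatic products, but the two colors may differ. Problems about infinite sum-product patterns in $\N$ and $\Q$ are collected by Kra, Moreira, Richter and Robertson \cite[Section 5]{KMRR}, and some of them are answered by Li and Su \cite{LS}. We are concerned with the following one.

\begin{question}\label{question}
Given a finite coloring of an infinite field, are there infinite sets $B_1,B_2$ such that $(B_1+B_2)\cup B_1B_2$ is monochromatic?
\end{question}

We show that the answer is yes. Moreover, the sets themselves can be given the same color, and there can be any finite number of them.

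\begin{theorem}[see also Theorem \ref{thm_precise}]\label{thm_main}
Let $K$ be an infinite field and let $k\in\N$. For every finite coloring $K=C_1\cup\dots\cup C_r$ there are a color $C_i$ and pairwise disjoint infinite sets $B_1,\dots,B_k\subset K^*$ such that
$$\bigcup_{a}B_a\ \cup\ \bigcup_{a\neq b}(B_a+B_b)\ \cup\ \bigcup_{a\neq b}B_aB_b\ \subset\ C_i.$$
\end{theorem}

Taking $k=2$ and one element from each set recovers the partition theorems of \cite{BM} and \cite{BS}. The results of \cite{Alweiss,OpenAI} give, in characteristic zero, arbitrarily large finite sets $B_a$, but not infinite ones. As far as we know, Theorem \ref{thm_main} is new already for $k=2$ and $K=\Q$.

Every infinite field has a countable subfield, so from now on $K$ is countable. We will deduce Theorem \ref{thm_main} from a result about actions of the affine group $\AK$, which is generated by the maps $A_u:x\mapsto x+u$ and $M_u:x\mapsto ux$. Its statement requires two notions. We write $\T$ for the unit circle.

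\begin{definition}\label{def_intro}
A \emph{double F\o lner sequence} \cite{BM} is a sequence $(F_N)$ of non-empty finite subsets of $K$ with $|F_N\cap gF_N|/|F_N|\to1$ for all $g\in\AK$. A \emph{quadratic phase} is a function $q:K\to\T$ for which there is an additive character $\xi$ of $K$, called the \emph{polarization} of $q$, such that
\begin{equation}\label{eq_quad}
q(y+u)=q(y)q(u)\xi(uy)\qquad\text{for all }y,u\in K.
\end{equation}
\end{definition}

\begin{theorem}\label{thm_ergodic}
Let $\AK$ act on a probability space $(X,\mu)$ by measure preserving transformations, let $\phi,f,g\in L^\infty(X)$ and put
$$\kappa(u)=\int_X\phi(y)f(A_uy)g(M_uy)\,d\mu(y).$$
For every $\eps>0$ there is a linear combination $p$ of functions $q\chi$, with $q$ a quadratic phase and $\chi$ a character of $K^*$, such that
$$\limsup_{N\to\infty}\frac1{|F_N|}\sum_{u\in F_N\setminus\{0\}}|\kappa(u)-p(u)|\leq\eps$$
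for every double F\o lner sequence $(F_N)$. In particular the averages of $\kappa$ along $(F_N)$ converge, and the limit does not depend on $(F_N)$.
\end{theorem}

The ergodic theorem of \cite{BM} concerns the averages of $\kappa$ for $\phi=1$. Kousek \cite{Kousek} treated the averages of triple intersections under the assumption that the translations act ergodically. Theorem \ref{thm_ergodic} is in the spirit of the decomposition of correlation sequences in \cite{BHK}, and the functions $q\chi$ are the obstructions that Green and Sanders \cite{GS} identified in fields of prime order.

The same tools give an infinite form of the density theorem \cite[Theorem 1.5]{BM}.

\begin{theorem}\label{thm_density}
Let $(F_N)$ be a double F\o lner sequence and let $E\subset K$ satisfy $\limsup_N|E\cap F_N|/|F_N|>0$. Then there are $\lambda\in K^*$ and infinite sets $B_1,B_2\subset K$ with $(B_1+B_2)\cup B_1B_2\subset\lambda E$.
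\end{theorem}

The dilation cannot be omitted. In \cite[Section 6.4]{BM} it was proposed to reach $\{x,y,x+y,xy\}$ by showing that every set $B$ of positive measure has $\mu(B\cap A_{-u}B\cap M_{1/u}B)>0$ for some $u\neq0$, and a quantitative form of this was conjectured in \cite{Kousek}. We show that it is false in every countable field (Theorem \ref{thm_counter}).

Section \ref{sec_prelim} sets up notation, proves a correspondence principle for infinite patterns and states the structure theorem behind Theorem \ref{thm_ergodic}. That theorem is proved in Section \ref{sec_ergodic}. In Section \ref{sec_color} we prove Theorem \ref{thm_main}. Section \ref{sec_density} contains Theorem \ref{thm_density} and the counterexamples, and Section \ref{sec_remarks} discusses the limits of the method.

\section{Preliminaries}\label{sec_prelim}

\subsection{Actions of $\AK$ and invariant means}
A \emph{system} is a probability space $(X,\mu)$ with a measure preserving action of $\AK$. We write $y+t$ and $cy$ for $A_ty$ and $M_cy$, so that $c(y+t)=cy+ct$. Identities between functions on $X$ are meant almost everywhere. The orthogonal projections of $L^2(X)$ onto the functions invariant under translations, under dilations and under $\AK$ are denoted by $P_A$, $P_M$ and $P$.

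Double F\o lner sequences exist \cite[Proposition 2.4]{BM}. By a \emph{mean} we will understand a functional
$$\E_u\psi(u)=\lim_{N\to\mathcal U}\frac1{|F_N|}\sum_{u\in F_N}\psi(u),\qquad\psi\in\ell^\infty(K),$$
where $(F_N)$ is a double F\o lner sequence and $\mathcal U$ is a non-principal ultrafilter. A mean is invariant under $\AK$ and ignores finite sets, so we may restrict $u$ to $K^*$. For a bounded family $(a_u)$ in a Hilbert space, $\E_ua_u$ is defined weakly. In an iterated mean such as $\E_c\E_u$ the inner mean is taken first, and the order matters.

We identify $\ell^\infty(K)$ with $C(\beta K)$, where $\beta K$ is the Stone--\v Cech compactification. A mean is then an invariant Baire probability measure $\nu$ on $\beta K$. We say that a system $X$ \emph{lies over $K$} if it comes with an equivariant measurable map to $\beta K$. In that case we regard bounded functions on $K$ as functions on $X$, and (\ref{eq_quad}) holds for $y\in X$ and $u\in K$.

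The compact metrizable group $\Kh$ of additive characters is written additively. It is a vector space over $K$, with $(c\alpha)(u)=\alpha(cu)$.

\subsection{Some known results}
We use the following results of Bergelson and Moreira.

\begin{theorem}[{\cite[Lemmas 3.1 and 3.2]{BM}}]\label{thm_BM}
In every system $P_AP_M=P_MP_A=P$, and for $f,g\in L^2(X)$ and every mean,
$$\E_u\int f(y+u)g(uy)\,d\mu(y)=\int Pf\cdot Pg\,d\mu.$$
\end{theorem}

The next facts are classical, and hold for both groups $(K,+)$ and $(K^*,\times)$. Let $(V_u)$ be a unitary representation. By the \emph{mean ergodic theorem}, $\E_uV_uh$ is the projection of $h$ onto the invariant vectors. By \emph{Wiener's lemma}, a positive definite function $\Phi=\widehat\sigma$ satisfies $\E_u\overline{\alpha(u)}\Phi(u)=\sigma(\{\alpha\})$ and $\E_u|\Phi(u)|^2=\sum_\alpha\sigma(\{\alpha\})^2$; also $\E_u|\langle V_uh,h'\rangle|=0$ whenever $h$ is orthogonal to all eigenvectors. Finally we have the \emph{van der Corput inequalities}
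\begin{equation}\label{eq_vdc}
\|\E_ua_u\|^2\leq\E_c\E_u\langle a_u,a_{cu}\rangle,\qquad\|\E_ua_u\|^2\leq\E_t\E_u\langle a_{u+t},a_u\rangle.
\end{equation}
To see them, give bounded families the inner product $\E_u\langle a_u,a'_u\rangle$. The map $a\mapsto\E_ua_u$ is a contraction invariant under shifts of the index, and by the mean ergodic theorem the right hand side is the squared norm of the shift invariant part of $a$.

\subsection{Quadratic phases}
The quadratic phases form a group $\cQ$ under pointwise multiplication. It contains the additive characters and is invariant under $q\mapsto q(c\,\cdot)$.

\begin{lemma}\label{lem_quad}
\begin{enumerate}
\item Every $\xi\in\Kh$ is the polarization of some $q\in\cQ$.
\item If $q\neq1$ and $c\neq\pm c'$, then $q(c\,\cdot)\neq q(c'\cdot)$.
\item For $q\in\cQ$ and a character $\chi$ of $K^*$ we have $\E_uq(u)\chi(u)=0$ unless $q=1$ and $\chi=1$.
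\end{enumerate}
\end{lemma}
\begin{proof}
(1) The law $(u,z)(u',z')=(u+u',zz'\xi(uu'))$ makes $K\times\T$ an abelian group. Since $\T$ is divisible, the projection to $K$ has a homomorphic section $u\mapsto(u,q(u))$.

(2) The polarization of $q(c\,\cdot)$ is $c^2\xi$, which settles the case $\xi\neq0$. If $\xi=0$ then $q$ is a non-zero vector of $\Kh$.

(3) A non-trivial character of either group has mean zero, by invariance. If $\xi\neq0$, the translates $q(\cdot+t)=q(t)q(\cdot)\xi(t\,\cdot)$ are orthonormal in $L^2(\nu)$ and have the same mean, which vanishes by Bessel's inequality. So every $q\neq1$ has mean zero. By (2), $q\chi$ then has infinitely many orthonormal dilates, and Bessel's inequality applies again.
\end{proof}

\subsection{A correspondence principle}
Fix a mean and a system $X$. For $\psi\in\ell^\infty(K)$ and $\phi,f,g\in L^\infty(X)$ put
$$\Lambda(\psi,\phi,f,g)=\E_u\psi(u)\int\phi(y)f(y+u)g(uy)\,d\mu(y).$$
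This is at most $\|\psi\|_{L^1(\nu)}\|\phi\|_1\|f\|_\infty\|g\|_\infty$ in absolute value. Bounded bilinear forms on $L^1(\nu)\times L^1(\mu)$ have bounded kernels, so there is a unique $W_{f,g}\in L^\infty(\nu\times\mu)$ with
$$\Lambda(\psi,\phi,f,g)=\iint\psi(x)\phi(y)W_{f,g}(x,y)\,d\nu(x)\,d\mu(y).$$
The kernel is bilinear in $(f,g)$, and we have $W_{1,1}=1$ and $|W_{f,g}|\leq W_{|f|,|g|}$. By Theorem \ref{thm_BM},
\begin{equation}\label{eq_L1}
\|W_{f,g}\|_1\leq\int P|f|\cdot P|g|\,d\mu.
\end{equation}
One may think of $W_{1_E,1_E}(x,y)$ as the probability that $x+y$ and $xy$ lie in $E$ when $x$ is chosen before $y$. It is in general not symmetric, and infinite patterns need both orders.

Suppose now that $X$ lies over $K$ and that $\mu$ projects to $\nu$. We then view $W_{f,g}$ as a function on $X\times X$. The alternating construction below is modelled on the ones used for sumsets in \cite{MRR,Host}.

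\begin{proposition}\label{prop_corr}
Let $D,E,E'\subset K$ and let $W=W_{1_E,1_{E'}}$. If
$$\int_{X^k}\prod_a1_D(y_a)\prod_{a\neq b}W(y_a,y_b)\,d\mu^k>0,$$
where the second product is over ordered pairs, then there are pairwise disjoint infinite sets $B_1,\dots,B_k\subset D\setminus\{0\}$ with $B_a+B_b\subset E$ and $B_aB_b\subset E'$ for all $a\neq b$.
\end{proposition}
\begin{proof}
For $D_1,\dots,D_k\subset K$ let $J(D_1,\dots,D_k)$ be the same integral with $1_{D_a}(y_a)$ in place of $1_D(y_a)$, and suppose it is positive. Let $\phi(y_2,\dots,y_k)$ be the result of integrating its integrand in $y_1$. Putting $D_b^u=D_b\cap(E-u)\cap(E'/u)$ we have
$$J(D_1,D_2^u,\dots,D_k^u)=\int\phi\prod_{b\geq2}1_E(y_b+u)1_{E'}(uy_b)\,d\mu^{k-1}.$$
We claim that
$$\E_u1_{D_1}(u)J(D_1,D_2^u,\dots,D_k^u)=\int\phi\cdot\Big(\int1_{D_1}(x)\prod_{b\geq2}W(x,y_b)\,d\nu(x)\Big)d\mu^{k-1}.$$
Both sides are $L^1$-continuous linear functionals of $\phi$, so it suffices to check this for products $\prod_b\phi_b(y_b)$. For these it holds because, by the definition of $W$, the function $u\mapsto\int\phi_b(y)1_E(y+u)1_{E'}(uy)\,d\mu$ agrees $\nu$-almost everywhere with $x\mapsto\int\phi_b(y)W(x,y)\,d\mu$.

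Since $0\leq W\leq1$, the inner integral in the claim is at least $\phi$, so the right hand side is at least $\int\phi^2>0$. Thus infinitely many $u\in D_1$ satisfy $J(D_1,D_2^u,\dots,D_k^u)>0$. By symmetry the same is true for every other index.

Start with $D_1=\dots=D_k=D$ and let $a$ run cyclically through $1,\dots,k$. At each step choose such a $u\in D_a$, non-zero and not chosen before, put it in $B_a$, and replace $D_b$ by $D_b^u$ for all $b\neq a$. If $u\in B_a$ is chosen before $u'\in B_b$ and $a\neq b$, then $u'\in(E-u)\cap(E'/u)$.
\end{proof}

\subsection{Deriving Theorem \ref{thm_ergodic} from a structure theorem}
We now describe the functions that determine $W_{f,g}$.

\begin{definition}
Let $X$ lie over $K$. A \emph{frequency} is a measurable map $y\mapsto\theta_y$ from $X$ to $\Kh$ with $\theta_{y+t}=\theta_y$ and $\theta_{cy}=c\theta_y$ for all $t\in K$, $c\in K^*$. A function $G\in L^\infty(X)$ is a \emph{relative eigenfunction} if for some frequency $G(y+t)=\theta_y(t)G(y)$ for all $t$. A function is \emph{structured} if it has the form $qG$, with $q\in\cQ$ and $G$ a relative eigenfunction.
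\end{definition}

Relative eigenfunctions are closed under products, conjugation and dilations (the function $G(c\,\cdot)$ has frequency $c^2\theta$). Hence the closed span of the structured functions is $L^2(\cB)$ for a $\sigma$-algebra $\cB=\cB(X)$. Let $F=qG$, let $\xi$ be the polarization of $q$ and put $e(y)=\theta_y(1)$. Then $e(uy)=\theta_y(u)$, so
\begin{equation}\label{eq_struct}
F(y+u)=q(u)F(y)\,(\xi e)(uy),\qquad W_{F,g}(x,y)=q(x)F(y)W_{1,\xi eg}(x,y).
\end{equation}
Here $\xi e$ is the pointwise product of two functions on $X$.

An \emph{enlargement} of $X$ is the space $X\times\Kh^{\N}$, with the action
$$(y,(\theta_j))+t=(y+t,(\theta_j)),\qquad c(y,(\theta_j))=(cy,(c\theta_j)),$$
together with an invariant probability measure that projects to $\mu$.

\begin{theorem}\label{thm_structure}
Let $X$ lie over $K$ and let $f_1,\dots,f_r\in L^\infty(X)$. There is an enlargement $X'$ of $X$ such that the functions $\tilde f_i=\E(f_i\mid\cB(X'))$ satisfy $W_{f_i,g}=W_{\tilde f_i,g}$ for every $i$, every $g\in L^\infty(X')$ and every mean.
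\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm_ergodic}]
Replacing $X$ by $X\times\beta K$ and then by the enlargement given by Theorem \ref{thm_structure} does not change $\kappa$. Write $f=(f-\tilde f)+(\tilde f-f')+f'$, where $f'$ is a finite sum of structured functions close to $\tilde f$ in $L^2$. The contribution $\kappa_0$ of the first term satisfies $\E_u|\kappa_0(u)|=0$ for every mean, and that of the second is uniformly small. By (\ref{eq_struct}), a structured function $F$ contributes $q(u)\int\phi(y)F(y)(\xi eg)(uy)\,d\mu$. Split $\xi eg$ into a finite sum of eigenfunctions for the dilations, a function small in $L^2$, and a function orthogonal to all such eigenfunctions. These three parts give a linear combination of functions $q\chi$, a uniformly small term, and a term whose absolute value has mean zero by Wiener's lemma.

We obtain $p$ with $\E_u|\kappa(u)-p(u)|\leq\eps$ for all means at once, which is the first assertion. The second follows from Lemma \ref{lem_quad}(3).
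\end{proof}

\section{Proof of the structure theorem}\label{sec_ergodic}
Fix a mean. For a function $f$ on a system $X$ with $|f|\leq1$, put
$$\Delta_tf(y)=f(y+t)\overline{f(y)},\qquad\rho_t=P_A\Delta_tf,\qquad b_w(y)=\rho_w(y/w),$$
$$\cD f=\E_wb_w,\qquad\Phi_c(t)=\int\rho_t(y)\overline{\rho_{ct}(y/c)}\,d\mu(y).$$
Note that $\Phi_c(w)=\langle b_w,b_{cw}\rangle$ for $w\neq0$. Since $\sum z_t\bar z_{t'}\rho_{t-t'}=P_A|\sum z_tf(\cdot+t)|^2$, the function $t\mapsto\rho_t(y)$ is positive definite for almost every $y$. Products and averages of positive definite functions are positive definite, so $\Phi_c$ is positive definite on $(K,+)$, and $\Phi_c(0)\leq1$.

We first show that $\cD f$ controls the averages without a weight $\psi$. As in \cite{BM}, we begin with the van der Corput inequality in the multiplicative group.

\begin{lemma}\label{lem_control}
If $|\phi|,|f|,|g|\leq1$, then
$$|\Lambda(1,\phi,f,g)|^4\leq\E_c\E_t\Phi_c(t)\leq\|\cD f\|_2^2.$$
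\end{lemma}
\begin{proof}
Let $a_u(y)=\phi(y/u)f(y/u+u)$. Then $\Lambda(1,\phi,f,g)=\int g\,\E_ua_u\,d\mu$. By (\ref{eq_vdc}) and the change of variable $y\mapsto uy$,
$$|\Lambda(1,\phi,f,g)|^2\leq\E_c\E_u\int\phi(y)\overline{\phi(y/c)}\,a_u^c(y)\,d\mu\leq\E_c\|\E_ua^c_u\|_2,$$
where $a^c_u(y)=f(y+u)\overline{f(y/c+cu)}$. Fix $c\neq\pm1$. The change of variable $y\mapsto y-u$ gives
$$\langle a^c_{u+t},a^c_u\rangle=\int\Delta_tf(y)\,\overline{\Delta_{ct}f\big(y/c+(c-c^{-1})u\big)}\,d\mu.$$
By the mean ergodic theorem its mean in $u$ is $\int\Delta_tf(y)\overline{\rho_{ct}(y/c)}\,d\mu$. This equals $\Phi_c(t)$, because $\rho_{ct}(y/c)$ is translation invariant. So $\|\E_ua^c_u\|_2^2\leq\E_t\Phi_c(t)$ by (\ref{eq_vdc}), and the first inequality follows from the Cauchy--Schwarz inequality.

If $\Phi=\widehat\sigma$ is positive definite, the numbers $|F_N|^{-2}\sum_{t,t'\in F_N}\Phi(t-t')$ are all at least $\sigma(\{0\})=\E_t\Phi(t)$, and they converge to it. Apply the lower bound to each $\Phi_c$, take the mean in $c$, and apply the convergence to $\E_c\Phi_c$. This yields
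$$\E_c\E_t\Phi_c(t)\leq\E_t\E_c\Phi_c(t)=\E_t\E_c\langle b_t,b_{ct}\rangle=\E_t\langle b_t,\cD f\rangle=\|\cD f\|_2^2.\qedhere$$
\end{proof}

To allow a weight we will pass to $X\times X$. The next two lemmas bring the resulting information back to $X$, which from now on lies over $K$. We write $h\otimes\bar h$ for the function $h(y)\overline{h(y')}$.

\begin{lemma}\label{lem_linear}
If $\E_w\,b_w\otimes\overline{b_w}\neq0$, then $\cD(\bar\zeta f)\neq0$ for some $\zeta\in\Kh$.
\end{lemma}
\begin{proof}
Let $\mathcal H$ be the Hilbert space obtained from the bounded families $(a_w)_{w\in K^*}$ in $L^2(X)$ with the inner product $\E_w\langle a_w,a'_w\rangle$. Thus $b=(b_w)\in\mathcal H$. Define unitary operators by $(T_\alpha a)_w=\alpha(w)a_w$ and $(V_ca)_w=a_{cw}$. They satisfy $V_cT_\alpha=T_{c\alpha}V_c$. So, if $\gamma$ denotes the map $\zeta\mapsto c\zeta+\alpha$ of $\Kh$, the formula $\pi(\gamma)=T_\alpha V_c$ defines a representation of the group of such maps. We call $c$ the slope of $\gamma$ and put
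$$R(\gamma)=\langle b,\pi(\gamma)b\rangle=\E_w\overline{\alpha(w)}\Phi_c(w).$$
By Wiener's lemma $R\geq0$, and the sum of $R(\gamma)$ over all $\gamma$ of a given slope is at most $1$. Also $R(\gamma^{-1})=R(\gamma)$. By (\ref{eq_vdc}) and Wiener's lemma,
$$0<\|\E_wb_w\otimes\overline{b_w}\|^2\leq\E_c\E_w|\Phi_c(w)|^2=\E_c\sum_{\gamma\text{ of slope }c}R(\gamma)^2.$$
Hence there are $\delta>0$, a set $S\subset K^*$ of positive mean and maps $\gamma_c$ of slope $c$, for $c\in S$, with $R(\gamma_c)\geq\delta$.

Let $x_c=\pi(\gamma_c)b\otimes\pi(\gamma_c^{-1})b$ for $c\in S$, and $x_c=0$ otherwise. Since $\langle b\otimes b,x_c\rangle\geq\delta^21_S(c)$, we have $\E_cx_c\neq0$. So (\ref{eq_vdc}) gives
$$\E_d\E_c\,1_S(c)1_S(cd)\,R(\gamma_c^{-1}\gamma_{cd})\,R(\gamma_{cd}\gamma_c^{-1})>0.$$
Choose $d\neq1$ and $\delta'>0$ such that, for a set of $c$ of positive mean, $c,cd\in S$ and both values of $R$ are at least $\delta'$. Both arguments of $R$ have slope $d$, and at most $1/\delta'$ maps of slope $d$ have $R\geq\delta'$. Thus on a set $S'\subset S$ of positive mean the maps $\eta=\gamma_c^{-1}\gamma_{cd}$ and $\eta'=\gamma_{cd}\gamma_c^{-1}$ do not depend on $c$.

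As $d\neq1$, these maps have unique fixed points $\zeta$ and $\zeta'$. For $c\in S'$ we have $\gamma_c\eta\gamma_c^{-1}=\eta'$, so $\gamma_c(\zeta)=\zeta'$, which means that $\pi(\gamma_c)=T_{\zeta'}V_cT_{-\zeta}$. The numbers $\langle T_{-\zeta'}b,V_cT_{-\zeta}b\rangle$ are values of $R$. They are therefore non-negative for all $c$, and they are at least $\delta$ on $S'$. By the mean ergodic theorem $b'=T_{-\zeta}b$ has a non-zero $V$-invariant part, that is, $\E_c\E_w\langle b'_w,b'_{cw}\rangle>0$. But $b'$ is the family attached to $\bar\zeta f$, because $\Delta_w(\bar\zeta f)=\overline{\zeta(w)}\Delta_wf$. The second inequality of Lemma \ref{lem_control} completes the proof.
\end{proof}

\begin{lemma}\label{lem_twist}
If $W_{f,g}\neq0$ for some $g\in L^\infty(X)$, then $\cD(\bar qf)\neq0$ for some $q\in\cQ$.
\end{lemma}
\begin{proof}
Take $\psi,\phi$ with $\Lambda(\psi,\phi,f,g)\neq0$. By the Cauchy--Schwarz inequality,
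$$0<\E_u\Big|\int\phi(y)f(y+u)g(uy)\,d\mu\Big|^2=\Lambda(1,\phi\otimes\bar\phi,f\otimes\bar f,g\otimes\bar g),$$
the right hand side being computed in the system $X\times X$. So $\cD(f\otimes\bar f)\neq0$ by Lemma \ref{lem_control}.

For $\alpha\in\Kh$ let $H_\alpha=\{h\in L^2(X):h(y+t)=\alpha(t)h(y)\text{ for all }t\}$. The projection onto $H_\alpha$ is $Q_\alpha h=\alpha\cdot P_A(\bar\alpha h)$. The translation invariant functions on $X\times X$ form the orthogonal sum of the spaces $H_\alpha\otimes\overline{H_\alpha}$. Hence
$$P_A\Delta_w(f\otimes\bar f)=\sum_{\alpha}Q_\alpha\Delta_wf\otimes\overline{Q_\alpha\Delta_wf}.$$
For $w\neq0$ write $\alpha=w\xi$. The function $b_w^\xi(y)=(Q_{w\xi}\Delta_wf)(y/w)$ lies in $H_\xi$. It follows that $\cD(f\otimes\bar f)$ lies in $\bigoplus_\xi H_\xi\otimes\overline{H_\xi}$, with components $\E_wb^\xi_w\otimes\overline{b^\xi_w}$. Fix $\xi$ for which this component is non-zero, and choose $q_0\in\cQ$ with polarization $\xi$.

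By (\ref{eq_quad}), $\Delta_w(\bar q_0f)(y)=\overline{q_0(w)\xi(wy)}\Delta_wf(y)$. Therefore $b^\xi_w(y)=q_0(w)\xi(y)b'_w(y)$, where $(b'_w)$ is the family attached to $\bar q_0f$. So $\E_wb'_w\otimes\overline{b'_w}\neq0$, and Lemma \ref{lem_linear} gives the conclusion with $q=q_0\zeta$.
\end{proof}

\begin{lemma}\label{lem_eigen}
If $\cD f\neq0$, then $f$ is not orthogonal to some relative eigenfunction on some enlargement of $X$.
\end{lemma}
\begin{proof}
For $t\in K$ let $s_t(y)=\E_w\rho_{tw}(y/w)$, a weak mean in $L^2(X)$. For almost every $y$ the function $t\mapsto s_t(y)$ is positive definite and $s_0(y)\leq1$. By Bochner's theorem there is a measurable family of probability measures $\sigma_y$ on $\Kh$ with
$$\int\theta(t)\,d\sigma_y(\theta)=s_t(y)+1-s_0(y).$$
Each $s_t$ is translation invariant. Invariance of the mean gives $s_t(cy)=s_{ct}(y)$, and $s_t(y)=\cD f(ty)$ for $t\neq0$. So $\sigma_{y+t}=\sigma_y$, and $\sigma_{cy}$ is the image of $\sigma_y$ under $\theta\mapsto c\theta$. Thus $d\sigma_y(\theta)\,d\mu(y)$ is an invariant measure on $X\times\Kh$. Setting the remaining coordinates equal to $0$, we obtain an enlargement on which the coordinate $\theta$ is a frequency.

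The function $G(y,\theta)=\E_t\overline{\theta(t)}f(y+t)$ is bounded and satisfies $G(y+u,\theta)=\theta(u)G(y,\theta)$. Moreover
$$\langle G,f\rangle=\E_t\int\rho_t\cdot(\overline{s_t}+1-s_0)\,d\mu=\|\cD f\|_2^2+\int|P_Af|^2(1-s_0)\,d\mu>0.\qedhere$$
\end{proof}

The last step is a simple instance of Austin's method of sated extensions \cite{Austin}.

\begin{proof}[Proof of Theorem \ref{thm_structure}]
Define the energy of an enlargement $X'$ to be $\sum_i\|\E(f_i\mid\cB(X'))\|_2^2$. Structured functions remain structured when lifted to an extension, so passing to an extension does not decrease the energy. Countably many enlargements have a common extension which, after relabelling the coordinates, is again an enlargement: disintegrate each of them over $X$ and take the product of the fibre measures. Hence there is an enlargement $X'$ of maximal energy. It does not depend on a mean.

Suppose that $f=f_i-\tilde f_i$ has $W_{f,g}\neq0$ for some $g$ and some mean. Apply Lemma \ref{lem_twist} to a suitable multiple of $f$, and then Lemma \ref{lem_eigen}. We find an enlargement $X''$ of $X'$ with $\E(f\mid\cB(X''))\neq0$. Then $X''$ is an enlargement of $X$ with larger energy than $X'$, a contradiction.
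\end{proof}

\section{Proof of Theorem \ref{thm_main}}\label{sec_color}
Let $K=C_1\cup\dots\cup C_r$ be a partition and put $f_i=1_{C_i}$. Fix a mean, and let $(X,\mu)$ be the enlargement of $(\beta K,\nu)$ given by Theorem \ref{thm_structure} for $f_1,\dots,f_r$. Write $W_i=W_{f_i,f_i}$. By Proposition \ref{prop_corr} with $D=E=E'=C_i$, Theorem \ref{thm_main} is a consequence of the following statement.

\begin{theorem}\label{thm_precise}
For every $k$ there is a color $i$ such that
$$\int_{X^k}\prod_af_i(y_a)\prod_{a\neq b}W_i(y_a,y_b)\,d\mu^k>0.$$
\end{theorem}

As in \cite{GS}, the structure theorem reduces this to a Ramsey problem on compact groups. By (\ref{eq_struct}), the color of $y+u$ is tied to $uy$ through the factors $\xi e$. We will look for the products in the region where these factors are close to $1$.

Call $h$ a \emph{dilation eigenfunction} if $h(cy)=\chi(c)h(y)$ for all $c$ and some character $\chi$ of $K^*$. Such an $h$ is the product of $\chi$ and a dilation invariant function. The dilation eigenfunctions span $L^2(\cK)$ for a $\sigma$-algebra $\cK$. By Bessel's inequality, a function with infinitely many pairwise orthogonal dilates is orthogonal to $L^2(\cK)$.

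\begin{lemma}\label{lem_kron}
\begin{enumerate}
\item We have $W_{1,g}=W_{1,\E(g\mid\cK)}$. If $h$ is a bounded dilation eigenfunction with character $\chi$, then $W_{1,h}(x,y)=\chi(x)h(y)$.
\item Let $\theta:X\to\Kh$ be measurable with $\theta_{cy}=c\theta_y$ for all $c$, and let $e(y)=\theta_y(1)$. Then $\E(e\mid\cK)=1_{\{\theta=0\}}$.
\item If $q\in\cQ\setminus\{1\}$ and $G$ is a relative eigenfunction, then $\E(qG\mid\cK)=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) follows from Wiener's lemma and the definition of the kernel.

(2) The set $\{\theta=0\}$ is dilation invariant and $e=1$ on it. The function $\Phi(t)=\int_{\{\theta\neq0\}}\theta_y(t)\,d\mu$ is constant on $K^*$, by dilation invariance of $\mu$, and has mean zero by Wiener's lemma. So it vanishes on $K^*$. The inner product of the dilates of $e1_{\{\theta\neq0\}}$ by $c$ and $c'$ is $\Phi(c-c')$, so these dilates are pairwise orthogonal.

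(3) Let $F=qG$, and let $\xi,\theta,e$ be as in (\ref{eq_struct}). Part (2) applies to the characters $\theta'_y(u)=\xi(uy)\theta_y(u)$ and gives $\E(\xi e\mid\cK)=1_{\{\theta'=0\}}$. By (\ref{eq_struct}), part (1) and Lemma \ref{lem_quad}(3),
$$\int F\,d\mu=\iint W_{F,1}\,d\nu\,d\mu=\int q\,d\nu\int_{\{\theta'=0\}}F\,d\mu=0.$$
For $c\neq\pm c'$, the function $F(cy)\overline{F(c'y)}$ is again a non-trivial quadratic phase times a relative eigenfunction, by Lemma \ref{lem_quad}(2). Hence it also has integral zero, and $F$ has infinitely many pairwise orthogonal dilates.
\end{proof}

We now introduce coordinates on $X$. Choose structured functions $F^{(l)}=q_lG_l$, $l\in\N$, whose closed span contains $\tilde f_1,\dots,\tilde f_r$, and let $\xi_l,e_l$ be as in (\ref{eq_struct}). Let $Z$ be the dual of the countable subgroup of $\cQ$ generated by the $q_l$ and $\xi_l$. It is a compact metrizable group, which we write additively. Evaluation defines a map $n:X\to Z$. Put
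\begin{align*}
U_j&=\{z\in Z:|q_l(z)-1|<1/j\text{ and }|\xi_l(z)-1|<1/j\text{ for all }l\leq j\},\\
O_j&=\{y\in X:|e_l(y)-1|<1/j\text{ for all }l\leq j\},\qquad N_j=O_j\cap n^{-1}U_j.
\end{align*}
The sets $U_j$ form a decreasing base of neighborhoods of $0$.

The square integrable functions of the $f_i$, the $e_l$ and $n$ form a separable space. So we can choose a sequence $\iota$ of bounded dilation invariant functions, and a countable group of characters of $K^*$ with dual group $Y$ and evaluation map $v:X\to Y$, such that $\E(g\mid\cK)$ is a function of $(\iota,v)$ for every $g$ in that space. We write $Y$ multiplicatively. Non-trivial characters of $K^*$ are orthogonal to dilation invariant functions, so $v$ is Haar distributed and independent of $\iota$. Note that $n$ and $v$ are defined already on $\beta K$. Approximating by sums of dilation eigenfunctions, and using Lemma \ref{lem_kron}(1) and (\ref{eq_L1}), we get
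\begin{equation}\label{eq_mult}
\E(g\mid\cK)=h(\iota,v)\quad\Longrightarrow\quad W_{1,g}(x,y)=h\big(\iota(y),v(x)v(y)\big).
\end{equation}

Let $\omega=(\iota,v,(G_l),(e_l))$. It takes values in a standard Borel space; we denote its law by $\PP$, and its law conditioned on $\iota$ and on $v=t$ by $\PP(\cdot\mid\iota,t)$. We regard $O_j$ as a set of values of $\omega$. Each $e_l$ is translation invariant, hence a relative eigenfunction. So every monomial in the coordinates of $\omega$ and their conjugates is a relative eigenfunction times a dilation eigenfunction. By Lemma \ref{lem_kron}(3),
$$n\text{ is Haar distributed and independent of }\omega.$$
Write $\E(f_i\mid\omega,n)=p_i(\omega,n)$, so that $\sum_ip_i=1$. The function $\tilde f_i$ is a function of $(\omega,n)$, and $f_i$ vanishes where $\tilde f_i$ does. Hence $\tilde f_i>0$ wherever $p_i>0$. Finally let
$$h_{i,j}(\iota,t)=\E(f_i1_{N_j}\mid\iota,v=t)=\int_{O_j}\int_{U_j}p_i(\omega,z)\,dz\,d\PP(\omega\mid\iota,t).$$
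We say that the color $i$ \emph{persists at $(\iota,t)$} if $h_{i,j}(\iota,t)>0$ for all $j$.

\begin{lemma}\label{lem_near}
For every $j$ we have $\PP(O_j\mid\iota,t)>0$ for almost every $(\iota,t)$.
\end{lemma}
\begin{proof}
Expand $g=\prod_{l\leq j}|(1+e_l)/2|^{2L}$ into monomials in the $e_l^{\pm1}$. The coefficients are non-negative, and the constant one is $\big(\binom{2L}L4^{-L}\big)^j\geq(2L+1)^{-j}$. Lemma \ref{lem_kron}(2) applies to each monomial, so $\E(g\mid\cK)\geq(2L+1)^{-j}$. On the other hand $g\leq1_{O_j}+(1-1/(4j^2))^L$. It suffices to take $L$ large.
\end{proof}

\begin{lemma}\label{lem_positive}
We have $W_i(x,y)>0$ for almost every $(x,y)$ such that
\begin{equation}\label{eq_good}
p_i\big(\omega(y),n(x)+n(y)\big)>0\quad\text{and}\quad i\text{ persists at }\big(\iota(y),v(x)v(y)\big).
\end{equation}
\end{lemma}
\begin{proof}
For a function $H$ of $(\omega,n)$ put $SH(x,y)=H(\omega(y),n(x)+n(y))$. The map $S$ preserves $L^1$ norms, and $SF^{(l)}(x,y)=q_l(x)F^{(l)}(y)$. Let $\mathcal N$ be the set of pairs that satisfy (\ref{eq_good}) and $W_i(x,y)=0$. Then $S\tilde f_i>0$ on $\mathcal N$.

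Given $\delta>0$, choose $f'=\sum_{l\leq L}z_lF^{(l)}$ with $\|\tilde f_i-f'\|_1<\delta$, and then $j\geq L$ with $(2/j)\sum_l|z_l|\|F^{(l)}\|_\infty<\delta$. Let $h=h_{i,j}(\iota,v)$ and, for $\eps>0$, let
$$g=f_i1_{N_j}1_{\{h>\eps\}}/h.$$
Then $\E(g\mid\cK)=1_{\{h>\eps\}}$. Hence $Pg\leq1$, and by (\ref{eq_mult}) the kernel $W_{1,g}$ is the indicator function of the set where $h_{i,j}(\iota(y),v(x)v(y))>\eps$.

Theorem \ref{thm_structure} and (\ref{eq_L1}) give $\|W_{f_i,g}-W_{f',g}\|_1\leq\delta$. On $N_j$ we have $|\xi_le_l-1|<2/j$ for $l\leq L$, so by (\ref{eq_struct}),
$$|W_{f',g}-Sf'\cdot W_{1,g}|\leq\sum_{l\leq L}|z_l|\,\|F^{(l)}\|_\infty\,|W_{1,(\xi_le_l-1)g}|\leq\delta.$$
Therefore $\|W_{f_i,g}-S\tilde f_i\cdot W_{1,g}\|_1\leq3\delta$.

Since $0\leq g\leq f_i/\eps$, the kernel $W_{f_i,g}$ vanishes on $\mathcal N$, and so $\int_{\mathcal N}S\tilde f_i\cdot W_{1,g}\leq3\delta$. As $\eps\to0$, the function $W_{1,g}$ increases to $1$ on $\mathcal N$, by persistence. Thus $\int_{\mathcal N}S\tilde f_i\leq3\delta$ for every $\delta$, and $\mathcal N$ is null.
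\end{proof}

It remains to satisfy (\ref{eq_good}) for all ordered pairs among $k$ points. The additive condition will come from the next lemma.

\begin{lemma}\label{lem_add}
Let $\Sigma\subset Z$ meet every $U_j$ in a set of positive measure. Then the set $\Sigma_k$ of those $(n_1,\dots,n_k)\in\Sigma^k$ with $n_a+n_b\in\Sigma$ for all $a\neq b$ has positive measure.
\end{lemma}
\begin{proof}
The case $k=1$ is clear. Suppose that $\Sigma_{k-1}$ has positive measure. By continuity of translation in $L^1(Z^{k-1})$, so does $\Sigma_{k-1}\cap(\Sigma_{k-1}-(z,\dots,z))$ for all $z$ in some $U_j$. For $z\in\Sigma\cap U_j$, appending $z$ to a point of this intersection gives a point of $\Sigma_k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_precise}]
By the finite unions theorem \cite[Section 3.4]{GRS} there is $M$ with the following property: for every $r$-coloring of the non-empty subsets of $\{1,\dots,M\}$ there are disjoint non-empty sets $I_1,\dots,I_k$ all of whose non-empty unions have the same color.

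Take the following independent random variables: $\iota$, with the law it has on $X$; Haar distributed elements $\tau_1,\dots,\tau_M$ of $Y$ and $n_1,\dots,n_k$ of $Z$; and, for each $l\in\N$, a uniformly distributed point $z_l$ of $U_l$. For non-empty $I\subset\{1,\dots,M\}$ put $t_I=\prod_{s\in I}\tau_s$. Given all these variables, choose for each $I$ and $j$ a point $\omega_I^j$ according to $\PP(\cdot\mid\iota,t_I)$ conditioned on $O_j$. This is possible by Lemma \ref{lem_near}. The points $\omega^j_I$ are independent of the $z_l$ and the $n_a$.

The law of $(\omega^j_I,z_l)$ is absolutely continuous with respect to that of $(\omega,n)$. So almost surely there is a least color $i=\Psi^{j,l}(I)$ with $p_i(\omega_I^j,z_l)>0$. There are finitely many colorings of the sets $I$. Hence there is a (random) coloring $\Psi$ such that, for infinitely many $j$, we have $\Psi^{j,l}=\Psi$ for infinitely many $l$.

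Almost surely, $\Psi(I)$ persists at $(\iota,t_I)$ for every $I$. Indeed, if $h_{i,j_0}(\iota,t_I)=0$, then $p_i$ vanishes almost everywhere on $O_{j_0}\times U_{j_0}$ with respect to $\PP(\cdot\mid\iota,t_I)\times dz$. In that case, almost surely, $\Psi^{j,l}(I)\neq i$ for all $j,l\geq j_0$.

Apply the finite unions theorem to $\Psi$. As there are only countably many choices, we can fix $i$, $j$ and disjoint sets $I_1,\dots,I_k$ such that, with the notation $\omega_a=\omega^j_{I_a}$ and $v_a=t_{I_a}$, the following two statements hold together with positive probability:
\begin{enumerate}
\item $i$ persists at $(\iota,v_av_b)$ for all $a\neq b$;
\item the set $\Sigma=\{z\in Z:p_i(\omega_a,z)>0\text{ for all }a\}$ contains $z_l$ for infinitely many $l$.
\end{enumerate}
Since $\Sigma$ is independent of the $z_l$, statement (2) implies almost surely that $\Sigma$ meets every $U_l$ in positive measure. The $n_a$ are independent of everything else. So by Lemma \ref{lem_add} there is an event of positive probability on which (1) holds and $(n_1,\dots,n_k)\in\Sigma_k$.

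Write $\mathbf n=(n_a)$ and $\mathbf v=(v_a)$. For each $b$ let $\Xi_b(\mathbf n,\mathbf v)$ be the integral of $p_i(\omega,n_b)$, with respect to $\PP(\cdot\mid v=v_b)$, over the set of those $\omega$ such that
$$p_i(\omega,n_a+n_b)>0\quad\text{and}\quad i\text{ persists at }(\iota(\omega),v_av_b)\qquad\text{for all }a\neq b.$$
On our event, $\omega_b$ belongs to this set and $p_i(\omega_b,n_b)>0$. Given $(\mathbf n,\mathbf v)$, the law of $\omega_b$ is absolutely continuous with respect to $\PP(\cdot\mid v=v_b)$, because $\iota$ and $v$ are independent on $X$. Hence, almost surely on our event, $\Xi_b(\mathbf n,\mathbf v)>0$ for every $b$. The sets $I_a$ are disjoint, so $(\mathbf n,\mathbf v)$ is Haar distributed on $Z^k\times Y^k$. We conclude that $\int\prod_b\Xi_b\,d\mathbf n\,d\mathbf v>0$.

Condition (\ref{eq_good}) involves $x$ only through $n(x)$ and $v(x)$. Conditioning on all the $n(y_a)$ and $v(y_a)$, we see that $\int\prod_b\Xi_b\,d\mathbf n\,d\mathbf v$ is the $\mu^k$-measure of the set of $(y_1,\dots,y_k)$ such that $f_i(y_a)=1$ for all $a$ and every ordered pair $(y_a,y_b)$, $a\neq b$, satisfies (\ref{eq_good}). By Lemma \ref{lem_positive}, the integrand in the theorem is positive almost everywhere on this set.
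\end{proof}

\section{Sets of positive density}\label{sec_density}

\begin{proof}[Proof of Theorem \ref{thm_density}]
Choose a mean with $\delta=\E_u1_E(u)>0$. We use the notation of Section \ref{sec_color} for the partition $\{E,K\setminus E\}$, and put $f=1_E$ and $g_\lambda(y)=f(\lambda y)$. It suffices to find $\lambda$ for which
$$J_\lambda=\iint W_{f,g_\lambda}(x,y)W_{f,g_\lambda}(y,x)\,d\mu(x)\,d\mu(y)$$
is positive. Indeed, Proposition \ref{prop_corr} then gives infinite sets with $B_1+B_2\subset E$ and $\lambda B_1B_2\subset E$, and the sets $\lambda B_1$, $\lambda B_2$ are as required.

Let $F=qG$ be one of the functions $F^{(l)}$, and let $\theta'$ be as in the proof of Lemma \ref{lem_kron}(3). Write $\xi e=1_{\{\theta'=0\}}+d$, where $d=\xi e1_{\{\theta'\neq0\}}$. The first summand equals $\E(\xi e\mid\cK)$, so it is a function of $\omega$, and it is dilation invariant. By (\ref{eq_struct}),
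$$W_{F,1}=S(F1_{\{\theta'=0\}}),\qquad W_{F,g_\lambda}-W_{F,1}W_{1,g_\lambda}=SF\cdot W_{1,dg_\lambda}.$$
For $c\neq c'$ we have $d(cy)\overline{d(c'y)}=d((c-c')y)$, which is orthogonal to $L^2(\cK)$. Thus the subspaces $\overline{d(\cdot/\lambda)}L^2(\cK)$ are pairwise orthogonal. Since $|d|$ is the indicator function of a set in $\cK$, Bessel's inequality gives
$$\sum_\lambda\|\E(dg_\lambda\mid\cK)\|_2^2=\sum_\lambda\|\E(d(\cdot/\lambda)f\mid\cK)\|_2^2\leq1.$$
So $\E_\lambda\|W_{1,dg_\lambda}\|_1=0$ by Lemma \ref{lem_kron}(1) and (\ref{eq_L1}). Now approximate $\tilde f$ by linear combinations of the $F^{(l)}$ and use Theorem \ref{thm_structure} and (\ref{eq_L1}). We find that $W_{f,1}=SH$ for some function $0\leq H\leq1$ of $(\omega,n)$, and that
$$\E_\lambda\|W_{f,g_\lambda}-W_{f,1}W_{1,g_\lambda}\|_1=0.$$

Write $\E(f\mid\cK)=h(\iota,v)$. Then $W_{1,g_\lambda}(x,y)=h(\iota(y),v(\lambda)v(x)v(y))$ by (\ref{eq_mult}). The points $v(\lambda)$ are equidistributed in $Y$ with respect to the mean, and translation is continuous in $L^1$. With the substitutions $z=n(x)+n(y)$ and $t=v(\lambda)v(x)v(y)$ we obtain
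$$\E_\lambda J_\lambda=\int_Z\int_Y\Big(\int H(\omega,z)h(\iota(\omega),t)\,d\PP(\omega)\Big)^2dt\,dz.$$
We have $\int H(\omega(y),z)\,dz=P_Af(y)$ and $\int h(\iota(y),t)\,dt=P_Mf(y)$. So the Cauchy--Schwarz inequality and Theorem \ref{thm_BM} give
$$\E_\lambda J_\lambda\geq\Big(\int P_Af\cdot P_Mf\,d\mu\Big)^2=\|Pf\|_2^4\geq\delta^4.\qedhere$$
\end{proof}

The dilation is needed because of signs; an obstruction coming from the sign also appears in \cite{LS}. Along any double F\o lner sequence in $\Q$, the negative numbers have density $1/2$ and bounded sets have density $0$. So if $N_j$ grows fast enough, the set $E=\bigcup_jF_{N_j}\cap(-\infty,-j)$ has positive upper density, and it has finitely many elements above any given number. If $B_1+B_2\subset E$ with $B_1,B_2$ infinite, then both sets are unbounded below. Hence $B_1B_2$ contains a positive number and is not contained in $E$.

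Next we answer the question from \cite[Section 6.4]{BM}. The example consists of a relative eigenfunction together with its frequency.

\begin{theorem}\label{thm_counter}
For every countable field $K$ there are a system $(X,\mu)$ and a set $B\subset X$ with $\mu(B)>0$ such that $B\cap A_{-u}B\cap M_{1/u}B=\emptyset$ for all $u\in K^*$.
\end{theorem}
\begin{proof}
Let $X=\Kh\times\T^{K^*}$ with Haar measure, and define
$$(\theta,(z_b))+t=\big(\theta,(z_b\theta(b^2t))\big),\qquad c(\theta,(z_b))=\big(c\theta,(z_{bc})\big).$$
These are measure preserving actions of $(K,+)$ and $K^*$. For $y=(\theta,(z_b))$, both $c(y+t)$ and $cy+ct$ equal $(c\theta,(z_{bc}\theta(b^2c^2t)))$, so we have an action of $\AK$. Let
$$B=\{(\theta,(z_b)):\operatorname{Re}\theta(1)\leq0,\ |\arg z_1|<\pi/4\}.$$
Since $\theta(1)$ has integral zero, $\mu(B)>0$. If $y$ and $y+u$ lie in $B$, then $z_1$ and $z_1\theta(u)$ both have argument in $(-\pi/4,\pi/4)$, so $\operatorname{Re}\theta(u)>0$. But $uy\in B$ requires $\operatorname{Re}\theta(u)\leq0$.
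\end{proof}

\section{Some concluding remarks}\label{sec_remarks}
\subsection{}
Theorem \ref{thm_main} says nothing about the sum or product of two elements of the same set $B_a$. A version with infinitely many sets $B_a$ would give, on choosing one element from each, an infinite set that is monochromatic together with its pairwise sums and products. This is impossible in $\N$ \cite{Hindman}. Our method does not decide it in fields: it would require information about $W_i$ on the diagonal, which is a null set.

\subsection{}
It is natural to ask whether the sets $\sum_{a\in I}B_a$ and $\prod_{a\in I}B_a$, for all non-empty $I\subset\{1,\dots,k\}$, can be put in one color. This would contain both Theorem \ref{thm_main} and the theorem of Alweiss \cite{Alweiss}. We have proved it only for $|I|\leq2$. For $|I|=3$ one expects cubic phases to appear, since $6xyz$ is an alternating sum of the cubes of the subset sums of $x,y,z$.

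\subsection{}
For $K=\Q$ and $k\geq2$, giving the negative numbers a color of their own shows that Theorem \ref{thm_main} holds for colorings of the positive rationals. The proof does not extend to $\N$, which has no double F\o lner sequence \cite[Section 6.2]{BM}.

\end{document}
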